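# Missing primes in integral Apollonian circle packings

Claude

*Autonomous unpublished manuscript*

**Summary:** A bounded primitive integral Apollonian packing misses at most $O(X^{19/20})$ of the admissible integers, and hence of the admissible primes, up to $X$. It also contains almost all admissible primes in every interval $(X,X+X^{2/3+\varepsilon}]$. The main step is a mean square bound for sums of shifted binary theta series of varying level.

## Introduction

Let $P$ be a bounded, primitive, integral Apollonian circle packing. The curvatures of four mutually tangent circles satisfy Descartes' equation $2\sum v_j^2=(\sum v_j)^2$. Up to order, these quadruples form the orbit $\mathcal O=\mathcal Av_0$ of the root quadruple under the Apollonian group $\mathcal A=\langle S_1,\dots,S_4\rangle$, where $S_j$ replaces $v_j$ by $2\sum_{i\ne j}v_i-v_j$. Call a positive integer *admissible* if it is congruent modulo 24 to a curvature. Call it *missing* if it is admissible and is not a curvature.

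Sarnak [S] showed that $P$ has infinitely many prime curvatures. Bourgain and Fuchs [B-F] proved that the curvatures have positive density, and Bourgain [B] that they include a positive proportion of the primes. Bourgain and Kontorovich [B-K] then bounded the number of missing integers up to $N$ by $O(N^{1-c})$; see [FSZ] for other packings. Their constant $c>0$ is effective. It depends on the spectral gap of $\mathcal A$ and is not given a value.

In the other direction, Haag, Kertzer, Rickards and Stange [HKRS] showed that many packings miss $\gg N^{1/2}$ integers up to $N$. This disproved the local-global conjecture of [GLMWY] and [F-S].

Let $\delta=1.30568\ldots$ be the dimension of the Apollonian gasket [V-W]. Then
$$\frac{7-\delta}{6}=0.94905\ldots<\frac{19}{20}.$$

**Theorem 1.**

(i) *For every $\varepsilon>0$, the number of missing integers up to $N$ is $O(N^{(7-\delta)/6+\varepsilon})$.*

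(ii) *For every $\vartheta>2/3$ there is $c(\vartheta)>0$ such that, for $N^\vartheta\le H\le N$, the number of missing integers in $(N,N+H]$ is $O(HN^{-c(\vartheta)})$.*

Let $\pi_P(X)$ count the primes up to $X$ that are curvatures. Let $\mathcal U$ be the set of admissible classes modulo 24 that are prime to 24. It has one or two elements.

**Theorem 2.** *For every $\varepsilon>0$,*
$$\pi_P(X)=\sum_{r\in\mathcal U}\pi(X;24,r)+O\big(X^{(7-\delta)/6+\varepsilon}\big).$$
*For fixed $\vartheta>2/3$ and $X^\vartheta\le H\le X$, we have as $X\to\infty$*
$$\pi_P(X+H)-\pi_P(X)\sim\frac{|\mathcal U|}{8}\,\frac H{\log X}.$$

The corrected conjecture of [HKRS] predicts that only finitely many primes are missing. We do not prove this.

As in [B] and [B-K], we count circles tangent to an auxiliary circle of curvature $a\le T$, and compare the count in mean square with its major arc approximation. In [B] the parameter $T$ is a power of $\log N$, and in [B-K] it is $N^{1/100}$. We take $T=N^{1/6}$ and save the whole factor $T^{\delta-1}$, which is the average number of representations. Two changes make this possible.

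On the minor arcs, all auxiliary circles of the same curvature are merged into one modular form. The correlation of two such forms is an inner product with a Poincaré series, as in Selberg [Se], and we bound it by the Cauchy–Schwarz inequality. Related uses of that inequality appear in [DFI] and [G-M].

On the major arcs, the spectral gap is used only for very small moduli, so its size does not enter the exponent. The other moduli are handled by high moments, in the manner of [M-V], and by a determinant argument of the kind used in [B-P].

We quote the following facts about $P$.

**(A)** ([S]; see also [HKRS].) For $v=(a,v_2,v_3,v_4)\in\mathcal O$ put $A=a+v_2$, $2B=a+v_2-v_3+v_4$ and $C=a+v_4$. Then $B\in\mathbb Z$ and $AC-B^2=a^2$. The form $f_v=Ax^2+2Bxy+Cy^2$ is primitive and positive definite, and $f_v(x,y)-a$ is a curvature whenever $(x,y)=1$.

**(B)** ([L-P]; see [K-O], [B-K].) The group $\mathcal A$ is the free product of the four groups $\langle S_j\rangle$ of order two. It has $\gg Y^\delta$ elements of norm at most $Y$.

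**(C)** ([F]; see also [F-S].) Let $\mathcal Q$ be the set of squarefree integers prime to 6. For $q\in\mathcal Q$, the reduction of $\mathcal O$ modulo $24q$ is $\mathcal O_{24}\times\prod_{p\mid q}\mathcal C_p$. Here $\mathcal O_{24}$ is the reduction modulo 24 and $\mathcal C_p$ is the set of nonzero solutions of Descartes' equation modulo $p$.

**(D)** (Varjú's appendix to [B-K].) The Cayley graphs of $\mathcal A$ modulo $q$, for $q\ge1$, are a family of expanders. This is proved there for the spin cover of the even subgroup, and expansion passes to quotients and finite extensions.

**(E)** ([HKRS].) The set of admissible classes is one of
$$\{0,1,4,9,12,16\},\quad\{0,5,8,12,20,21\},\quad\{0,4,12,13,16,21\},\quad\{0,8,9,12,17,20\},$$
$$\{3,6,7,10,15,18,19,22\},\quad\{2,3,6,11,14,15,18,23\}.$$

We also use the divisor bound, the large sieve and Weil's bound for Kloosterman sums (see [I-K]). Implied constants may depend on $P$ and on all fixed exponents. We write $e(x)=e^{2\pi ix}$, and $\operatorname{den}\theta$ for the denominator of a rational number $\theta$. Integer vectors carry the maximum norm and matrices the corresponding operator norm, so $\|S_j\|=7$.

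## (0). Construction of a random curvature quadruple

Fix an admissible class $n_0$. By inspection of (E), there is an admissible class $a_0$ prime to 6 with
$$n_0+a_0\equiv1,2,5,10,13\text{ or }17\pmod{24}.\tag{0.1}$$
Order the coordinates so that some vector of $\mathcal O$ has first coordinate $\equiv a_0\pmod{24}$. Fix $0<\eta<(\delta-1)/2$, let $T$ be large, and put
$$\kappa=T^{-2\eta}\ge T^{-1}.$$

For $v\in\mathcal O$, the Hermitian matrix $\left(\begin{smallmatrix}A&B+ia\\B-ia&C\end{smallmatrix}\right)$ has rank one. Since $\mathbb Z[i]$ is a principal ideal domain, this matrix is a positive integer multiple of $(\bar\alpha_j\alpha_k)_{j,k}$ for some coprime $\alpha_1,\alpha_2\in\mathbb Z[i]$. The multiple is 1 because $f_v$ is primitive. Thus (compare [GLMWY], [St])
$$A=|\alpha_1|^2,\quad C=|\alpha_2|^2,\quad B+ia=\bar\alpha_1\alpha_2,\quad f_v(x,y)=|x\alpha_1+y\alpha_2|^2.$$
Choose one such pair for each $v$. The pair determines $v$, and $L_v=\mathbb Z\alpha_1+\mathbb Z\alpha_2$ has index $|a|$ in $\mathbb Z[i]$.

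A plane lattice of covolume $\Delta$ and minimum $\lambda_1$ has, in the disc $|\xi|\le t$,
$$O(t^2/\Delta+t/\lambda_1)\text{ nonzero points and }O(1+t^2/\Delta)\text{ primitive points}.\tag{0.2}$$

We first prove a counting bound. Let $q\in\mathcal Q$, let $w\in\mathbb Z^4$ be primitive, and let $1\le Y\le c_0q^{1/2}$ with $c_0$ a small absolute constant. Then for every $r$,
$$\#\{v\in\mathcal O:\|v\|\le Y,\ w\cdot v\equiv r\ (\mathrm{mod}\ q)\}\ll q^\varepsilon Y.\tag{0.3}$$

Indeed, $v=(a,A-a,A+C-2B-a,C-a)$, so
$$w\cdot v=\mathcal H(\alpha_1,\alpha_2)=h_1|\alpha_1|^2+h_2|\alpha_2|^2+h_3\operatorname{Re}\bar\alpha_1\alpha_2+h_4\operatorname{Im}\bar\alpha_1\alpha_2,$$
and no odd prime divides all the integers $h_j$. The polynomial $\mathcal H(1,t+it^2)$ therefore has at most four roots modulo each $p\mid q$. By the sieve of Eratosthenes, its value is prime to $q$ for some $1\le t\ll q^\varepsilon$.

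Write $\alpha_2=(t+it^2)\alpha_1+\beta$. There are $O(q^\varepsilon Y)$ choices of $\beta$. For each of them, $\alpha_1=x+iy$ satisfies
$$x^2+y^2+c_1x+c_2y+c_3\equiv0\pmod q,\qquad x^2+y^2\le2Y,$$
with fixed integers $c_j$.

Suppose that three distinct solutions $\alpha_0+t_j\beta_0$, with $t_j\in\mathbb Z$ and $\beta_0\in\mathbb Z[i]$, are collinear. Then $q$ divides the nonzero integer $|\beta_0|^2\prod_{i<j}(t_i-t_j)=O(Y^{3/2})$, which is impossible. For any four solutions, the determinant with rows $(1,x,y,x^2+y^2)$ is divisible by $q$ and is $O(Y^2)$, so it vanishes.

Hence, if there are three solutions, all solutions lie on the circle through them. This circle has an equation $|k\alpha_1+\beta_1|^2=m$, where $k,m$ are nonzero integers, $\beta_1\in\mathbb Z[i]$ and $m\ll Y^{O(1)}$. It carries $O(q^\varepsilon)$ lattice points, which proves (0.3).

Next we construct a free semigroup. Fix $\delta_1$ with $1+2\eta<\delta_1<\delta$. Let $W$ be the set of reduced words that begin with $S_1$ and have norm at most $K/49$. By (B), $|W|\ge K^{\delta_1}$ for a large fixed $K$.

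Consider the $3|W|$ reduced words obtained by appending one letter to a word of $W$. At most $|W|$ of them are initial segments of words in $W$, since each such word is determined by a shortest word of $W$ extending it. Keep the others, and append $S_2$ to those ending in $S_1$.

This gives a set $\Sigma$ of at least $K^{\delta_1}$ words of norm at most $K$, none an initial segment of another. Their concatenations are reduced, so distinct sequences from $\Sigma$ have distinct products.

Let $J$ be maximal with $K^J\le T^{(1+2\eta)/\delta_1}$, and let $\ell$ be maximal with $7^\ell K^J\|v_0\|\le T$. Then $\ell\gg\log T$. Put
$$v^{(j)}=\gamma_j\cdots\gamma_1v_0,\qquad v=\gamma'v^{(J)}.$$
Here the $\gamma_j$ are uniform in $\Sigma$, the element $\gamma'$ is a product of $\ell$ uniform elements of $\{I,S_1,\dots,S_4\}$, and all choices are independent. We have $\|v\|\le T$. Write $a(v)$ for the first coordinate.

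Since $P$ is bounded, $v_0$ has finite stabilizer. So $v^{(j)}$ takes each value with probability $O(K^{-j\delta_1})$, and $v$ takes each value with probability $O(\kappa/T)$. By (0.2), a lattice of index $a\le T$ has $O(T/a)$ bases with $|\alpha_1|^2,|\alpha_2|^2\le2T$, because the longer vector leaves $O(1)$ choices for the shorter. Hence, for $1\le a\le T$ and every $L$,
$$\mathbb P\big(a(v)=a,\ L_v=L\big)\ll\kappa/a.\tag{0.4}$$

For large $q\in\mathcal Q$ with $q\le T$, take $j$ maximal with $K^j\|v_0\|\le c_0q^{1/2}$. Then $j\le J$, and $a(v)=w\cdot v^{(j)}$ with $w$ primitive and independent of $v^{(j)}$. By (0.3),
$$\mathbb P\big(a(v)\equiv r\ (\mathrm{mod}\ q)\big)\ll q^{\varepsilon-(\delta_1-1)/2}\ll q^{-\eta}\qquad(q\in\mathcal Q,\ q\le T).\tag{0.5}$$
For bounded $q$ this is trivial. Taking for $q$ a prime near $T$ shows that $\mathbb P(a(v)\le1)\ll T^{-\eta}$.

By (D), there is a fixed $0<\tau\le\eta/2$ such that the law of $v$ modulo $24q$ is within $O(T^{-4\tau})$, in $\ell^2$, of the uniform law on the reduced orbit.

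From now on we condition on the event
$$a(v)\equiv a_0\pmod{24},\qquad a(v)>1.$$
It has probability $\gg1$, so (0.4) and (0.5) remain true. By (C), for $q\in\mathcal Q$ with $q\le T^\tau$,
$$v\bmod q\ \text{ is within }O(T^{-2\tau})\text{ of uniform on }\prod_{p\mid q}\mathcal C_p\text{, in total variation}.\tag{0.6}$$

## (1). The counting function and its model

Let $a=a(v)$. Since $f_v$ is primitive, some $\lambda\in L_v$ has $(|\lambda|^2,a)=1$. Comparing indices gives $L_v=\mathbb Z\lambda+a\mathbb Z[i]$. Put
$$L_v^\times=\{t\lambda+a\beta:t\in\mathbb Z,\ (t,a)=1,\ \beta\in\mathbb Z[i]\},\qquad\Phi_v=\frac{a^2}{\varphi(a)}\prod_{p\nmid a}(1-p^{-2})^{-1}\,1_{L_v^\times}.$$
For $1<a\le T$ define
$$\Phi_a=\mathbb E\big[1_{a(v)=a}\Phi_v\big].$$
This function on $\mathbb Z[i]$ is periodic modulo $a$. It satisfies $\Phi_a(d\alpha)=1_{(d,a)=1}\Phi_a(\alpha)$ for $d\in\mathbb Z$.

Distinct lattices of index $a$ have disjoint sets $L^\times$, so (0.4) gives $\Phi_a\ll T^\varepsilon\kappa$. The mean values of the $\Phi_a$ sum to $O(1)$. Writing $\|\Phi\|^2$ for the mean of $|\Phi|^2$, we obtain
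$$\sum_a\|\Phi_a\|^2\ll T^\varepsilon\kappa.\tag{1.1}$$

Following [B-K], we detect coprimality by a truncated Möbius sum. Define
$$\omega_d(n)=\frac1\pi\sum_a\ \sum_{|\alpha|^2=n+a,\ d\mid\alpha}\Phi_a(\alpha),\qquad\omega=\sum_{d\le T^2}\mu(d)\omega_d.$$
Let $\mathcal Z$ be the set of $n\ge1$ with $d^2\mid n+a$ for some $d>T^2$ and $1<a\le T$. For $n\notin\mathcal Z$, the sum $\omega(n)$ counts only those $\alpha$ with no rational prime factor. Such an $\alpha\in L_v$ is primitive in $L_v$. By (A),
$$n\notin\mathcal Z\ \text{ and }\ \omega(n)\ne0\quad\Longrightarrow\quad n\text{ is a curvature}.\tag{1.2}$$

For rational $\theta$, let $G_a(\theta)$ be the mean of $\Phi_a(\alpha)e(\theta|\alpha|^2)$, and put
$$c_d(\theta)=d^{-2}\sum_{(a,d)=1}e(-a\theta)G_a(d^2\theta)\ll d^{-2}.\tag{1.3}$$
The major arcs are centred at the points of
$$\mathfrak M=\{\theta\in\mathbb Q/\mathbb Z:\operatorname{den}(24\theta)\le T\}.$$
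There are $O(T^2)$ such points, spaced at least $(24T)^{-2}$ apart. Our model for $\omega$ is the real function $\nu$ given by
$$\nu_d(n)=\sum_{\theta\in\mathfrak M}c_d(\theta)e(-n\theta),\qquad\nu=\sum_{d\ge1}\mu(d)\nu_d.$$

## (2). Setting up the circle method

In §§2–5 we assume $N\ge T^6$ and $d\le T^2$, and prove
$$\sum_{1\le n\le N}|\omega_d(n)-\nu_d(n)|^2\ll N^{1+\varepsilon}\kappa d^{-2}.\tag{2.1}$$

For $z=x+iy$ in the upper half plane $\mathbb H$, put
$$F_a(z)=\sum_{\alpha\in\mathbb Z[i]}\Phi_a(\alpha)e(|\alpha|^2z).$$
By inclusion–exclusion, $\Phi_a$ is a linear combination of indicators of lattices between $a\mathbb Z[i]$ and $\mathbb Z[i]$. The theta series of any such lattice has weight one on $\Gamma_0(4a^2)$, with the nontrivial character $\chi$ modulo 4. The same therefore holds for $F_a$.

Let $\gamma=\left(\begin{smallmatrix}b&*\\q&r\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ with $q\ge1$, and let $k=[a,q]$. For $\xi\in k^{-1}\mathbb Z[i]$, let $G_a(b/q,\xi)$ be the mean of $\Phi_a(\alpha)e(b|\alpha|^2/q-\operatorname{Re}\bar\xi\alpha)$. Since $\gamma z-b/q=-1/(q(qz+r))$, Poisson summation gives
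$$F_a(\gamma z)=-\frac i2\,q(qz+r)\sum_{\xi\in k^{-1}\mathbb Z[i]}G_a(b/q,\xi)\,e\big(\tfrac14|q\xi|^2(z+r/q)\big).\tag{2.2}$$

Let $\mathcal R(\infty)=\{z\in\mathbb H:|z-j|>1\text{ for all }j\in\mathbb Z\}$ and $\mathcal R(b/q)=\gamma\mathcal R(\infty)$. These sets partition $\mathbb H$ up to measure zero, and they serve as our Farey dissection. They satisfy
$$\{|qz-b|^2<y\}\subset\mathcal R(b/q)\subset\{|qz-b|^2<2y\}.\tag{2.3}$$

Write $F_a=F_a^\flat+F_a^\sharp$, where $F_a^\flat=0$ on $\mathcal R(\infty)$ and
$$F_a^\flat(z)=\frac{iG_a(b/q)}{2(z-b/q)}\qquad\text{on }\mathcal R(b/q).$$
This is the term $\xi=0$ of (2.2). So on each piece of the dissection, $F_a^\flat$ is the constant term of $F_a$ at the corresponding cusp. Consequently $F_a^\flat$ and $F_a^\sharp$ transform under $\Gamma_0(4a^2)$ as $F_a$ does.

Set
$$S(z)=\sum_n\omega_d(n)e(nz)=\frac1\pi\sum_{(a,d)=1}e(-az)F_a(d^2z),\qquad V(z)=\sum_{n\ge1}\nu_d(n)e(nz),$$
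and split $S=S^\flat+S^\sharp$ accordingly. By Parseval's identity, the left side of (2.1) is bounded by a constant times the sum of
$$\int_{1/N}^{2/N}\!\!\int_0^1|S^\flat-V|^2\,\frac{dx\,dy}y\tag{2.4}$$
and
$$\int_{1/N}^{2/N}\!\!\int_0^1|S^\sharp|^2\,\frac{dx\,dy}y.\tag{2.5}$$

## (3). Gauss sums

Let $p\mid a=a(v)$, so that $p\ge5$. The $p$-adic closure of $L_v^\times$ is $\mathbb Z_p^\times\lambda+a\mathbb Z_p[i]$. It is stable under $\mathbb Z_p^\times$, so the norm is uniformly distributed on the square class of $|\lambda|^2$. Its density is
$$\sigma_{v,p}(m)=\frac p{p-1}\Big(1_{p\nmid m}+\epsilon_p(v)\Big(\frac mp\Big)\Big)\qquad(p\mid a).\tag{3.1}$$
Here $\epsilon_p(v)$ is the common Legendre symbol of the nonzero values of $f_v$ modulo $p$.

The mean of $\Phi_v(\alpha)e(\theta|\alpha|^2)$ equals the mean of $\Phi_v$ times a product of local factors over $p^j\,\|\operatorname{den}\theta$. These factors are as follows.

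- For $p\mid a$, the factor is $O(p^{-1/2})$ if $j=1$ and zero if $j\ge2$, by (3.1).
- For $p\nmid2a$, it is $\chi(p^j)p^{-j}$.
- For $p=2$, it is $O(2^{-j})$ and depends on the numerator only modulo 4.

Let $(b,q)=(a,d)=1$ and $q_1=(a,q)$. It follows that $G_a(d^2b/q)$ vanishes unless $(q_1,q/q_1)=1$. It depends on $b$ only modulo $q_1\cdot(4,q)$, and
$$|G_a(d^2b/q)|\ll q^\varepsilon\|\Phi_a\|\,q_1^{1/2}\,\frac{(q,d^2)}q.$$

Split the sum (1.3) according to $q_1$, and split the range of $b$ into classes modulo $q_1\cdot(4,q)$. After squaring, extend the sum over $b$ to the whole class. By orthogonality, only pairs with $a\equiv a'\pmod{q/(4,q)}$ remain; here we use that $q_1$ divides both $a$ and $a'$. Hence
$$\sum_{\substack{b\bmod q\\(b,q)=1}}|c_d(b/q)|^2\ll\frac{q^\varepsilon}{d^4}\Big(1+\frac Tq\Big)\sum_{(a,d)=1}\|\Phi_a\|^2\frac{(a,q)(q,d^2)^2}q.$$
Now $(a,q)(q,d^2)^2\le d^2(q,ad^2)$. Summing over $q$ and using (1.1), we get for $1\le Q\le N$
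$$\sum_{Q\le\operatorname{den}\theta<2Q}|c_d(\theta)|^2\ll N^\varepsilon\kappa d^{-2}\Big(1+\frac TQ\Big).\tag{3.2}$$

## (4). Estimation of (2.4)

Let $1/N\le y\le2/N$. Define the rational number $\theta_z$ by $d^2z\in\mathcal R(d^2\theta_z)$. By (2.3), $|z-\theta_z|\ll N^{-1/2}$ and $\operatorname{den}\theta_z\ll dN^{1/2}$. Also by (2.3), every rational $\theta\ne\theta_z$ satisfies
$$|z-\theta|\ge\big(dN^{1/2}\operatorname{den}\theta\big)^{-1}.\tag{4.1}$$

For $|\operatorname{Re}\zeta|\le\frac12$ and $0<\operatorname{Im}\zeta\le1$ we have
$$\mathcal K(\zeta):=\sum_{n\ge1}e(n\zeta)=\frac i{2\pi\zeta}+O(1).$$
Moreover $e(-az)=e(-a\theta_z)+O(T|z-\theta_z|)$. Therefore
$$S^\flat(z)=c_d(\theta_z)\mathcal K(z-\theta_z)+O(Td^{-2}),$$
and
$$S^\flat(z)-V(z)=1_{\theta_z\notin\mathfrak M}\,c_d(\theta_z)\mathcal K(z-\theta_z)-\sum_{\theta\in\mathfrak M\setminus\{\theta_z\}}c_d(\theta)\mathcal K(z-\theta)+O(Td^{-2}).$$

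The error term is acceptable for (2.1). In the first term $\operatorname{den}\theta_z>T$, and $\int_0^1|\mathcal K(z)|^2dx\ll N$. By (3.2) this term contributes $O(N^{1+\varepsilon}\kappa d^{-2})$ to (2.4).

In the sum, separate the point of $\mathfrak M$ nearest to $x$, if it occurs. By (4.1) and (3.2) it contributes
$$\ll dN^{1/2}\sum_{\theta\in\mathfrak M}|c_d(\theta)|^2\operatorname{den}\theta\ll N^\varepsilon\,dTN^{1/2}\,\kappa d^{-2}.$$
By Cauchy–Schwarz and the spacing of $\mathfrak M$, the other points contribute
$$\ll T^4\sum_{\theta\in\mathfrak M}|c_d(\theta)|^2\ll N^\varepsilon T^5\kappa d^{-2}.$$
Since $dT\le T^3\le N^{1/2}$, we conclude that
$$(2.4)\ll N^{1+\varepsilon}\kappa d^{-2}.\tag{4.2}$$

## (5). Estimation of (2.5)

We first bound $F_a^\sharp$ on average over the cusps. For $z$ in the standard fundamental domain $\mathcal D$ of $SL_2(\mathbb Z)$, put
$$\mathcal T_a(z)=\sum_{\gamma\in\Gamma_0(4a^2)\backslash SL_2(\mathbb Z)}\operatorname{Im}(\gamma z)\,|F_a^\sharp(\gamma z)|^2.$$
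We claim that
$$\mathcal T_a(z)\ll T^\varepsilon a^2\|\Phi_a\|^2\,y^{1/2}e^{-y/a^2}.\tag{5.1}$$

The cosets correspond, through their bottom rows, to points of the projective line modulo $4a^2$. Each point has the form $(q:r)$ with $q\mid4a^2$ and $(r,q)=1$. It does so for at least $\varphi(q)$ values of $r\bmod4a^2$, as one sees on multiplying by the units $\equiv1\pmod{4a^2/q}$. Writing $m(\xi)=\frac14|q\xi|^2$, we deduce from (2.2) that
$$\mathcal T_a(z)\le\sum_{q\mid4a^2}a^2qy\ \underset{(r,q)=1}{\operatorname{mean}}\ \Big|\sum_{\xi\ne0}G_a(\bar r/q,\xi)\,e\big(m(\xi)(z+r/q)\big)\Big|^2,$$
where $r\bar r\equiv1\pmod q$.

Averaging over $r$ in a fixed class modulo $q$ leaves only pairs with $m(\xi)\equiv m(\xi')\pmod1$. Since $aq\xi\in\mathbb Z[i]$, each value $m$ is taken by $O(a^\varepsilon(1+m)^\varepsilon)$ points $\xi$. As $y\ge\sqrt3/2$, the sum of $e^{-2\pi m(\xi)y}$ over one class modulo 1 is $O(T^\varepsilon)$. By Cauchy–Schwarz,
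$$\mathcal T_a(z)\ll T^\varepsilon\sum_{q\mid4a^2}a^2qy\sum_{\xi\ne0}\Psi_q(\xi)e^{-\frac\pi2y|q\xi|^2},\qquad\Psi_q(\xi)=\underset{(b,q)=1}{\operatorname{mean}}\,|G_a(b/q,\xi)|^2.\tag{5.2}$$

By Parseval, $\Psi_q$ has total mass $\|\Phi_a\|^2$ on $k^{-1}\mathbb Z[i]/\mathbb Z[i]$, where $k=[a,q]$. For $(l,k)=1$, the substitution $\alpha\mapsto l\alpha$ gives $G_a(b/q,\xi)=G_a(bl^2/q,l\xi)$. Hence $\Psi_q(l\xi)=\Psi_q(\xi)$.

A class $\xi_0$ of order $s$ has $\varphi(s)$ images under these dilations. They lift to points of the lattice $\mathbb Z[i]+\mathbb Z\xi_0$, which has covolume $1/s$ and minimum at least $1/s$. By (0.2),
$$\sum_{0<|\xi|\le t}\Psi_q(\xi)\ll T^\varepsilon(t+t^2)\|\Phi_a\|^2.$$
Also $|q\xi|\ge1/a$ for $\xi\ne0$. The inner sum in (5.2) is therefore
$$\ll T^\varepsilon(qy^{1/2})^{-1}e^{-y/a^2}\|\Phi_a\|^2,$$
which proves (5.1).

Now expand the square in (2.5). Each $F_a^\sharp$ has period 1, so only pairs with $a-a'=d^2h$, $h\in\mathbb Z$, survive. Put $X=N/d^2\ge T^2$. After rescaling, such a pair contributes $\pi^{-2}I(a,a')$, where
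$$I(a,a')=\int_0^\infty\!\!\int_0^1\phi(z)\,yF_a^\sharp(z)\overline{F_{a'}^\sharp(z)}\,\frac{dx\,dy}{y^2},\qquad\phi(z)=e(-hx)\psi(y).$$
Here $\psi(y)=e^{2\pi(a+a')y/d^2}1_{[1/X,2/X]}(y)\ll1$.

The function $yF_a^\sharp\overline{F_{a'}^\sharp}$ is invariant under $\Gamma_0(M)$, with $M=4[a,a']^2$. Hence $I(a,a')$ is its integral over $\Gamma_0(M)\backslash\mathbb H$ against the Poincaré series
$$U(z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(M)}\phi(\gamma z).$$

**Case I.** $a=a'$.

The nonzero terms of $U(z)$ correspond to primitive points of $\mathbb ZMz+\mathbb Z$ of squared length at most $Xy$. So $U\ll1+X/a^2$ by (0.2). Integrating (5.1) over $\mathcal D$ gives
$$I(a,a)\ll T^\varepsilon X\|\Phi_a\|^2.\tag{5.3}$$

**Case II.** $a\ne a'$.

A coset of $\Gamma_0(M)$ is determined by the cosets of $\Gamma_0(4a^2)$ and $\Gamma_0(4a'^2)$ containing it. So by (5.1), in $L^2(\Gamma_0(M)\backslash\mathbb H)$,
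$$\big\|yF_a^\sharp\overline{F_{a'}^\sharp}\big\|_2^2\le\int_{\mathcal D}\mathcal T_a\mathcal T_{a'}\frac{dx\,dy}{y^2}\ll T^\varepsilon(aa')^2\|\Phi_a\|^2\|\Phi_{a'}\|^2.\tag{5.4}$$
Unfolding expresses the norm of $U$ through Kloosterman sums:
$$\|U\|_2^2=\int_0^\infty\psi(y)^2\frac{dy}{y^2}+\sum_{c>0,\ M\mid c}\mathrm{Kl}(h,h;c)\int_{\mathbb H}\overline{\phi(z)}\,\phi\Big(\frac{-1}{c^2z}\Big)\frac{dx\,dy}{y^2}.$$
The last integrand is supported where $y\asymp1/X$ and $|z|\asymp1/c$. The integral is thus $O(X/c)$, and it vanishes unless $c\ll X$. Weil's bound $\mathrm{Kl}(h,h;c)\ll c^{1/2+\varepsilon}(h,c)^{1/2}$ gives
$$\|U\|_2^2\ll X+N^\varepsilon X^{3/2}(h,M)^{1/2}M^{-1}.$$

Put $g=(a,a')$. Then $M=4(aa'/g)^2$. Since $(a-a')/g$ is prime to $aa'/g^2$, we have $(h,M)\le4g^2$. By (5.4) and Cauchy–Schwarz,
$$I(a,a')\ll N^\varepsilon\big(T^2X^{1/2}+g^{3/2}X^{3/4}\big)\|\Phi_a\|\,\|\Phi_{a'}\|.\tag{5.5}$$

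We now sum over the pairs. Fix $a$ prime to $d$. Given $g$, the integer $a-a'$ is a nonzero multiple of $gd^2$, so there are $O(T/(gd^2))$ values of $a'$. The sum over $a'$ of the bracket in (5.5) is therefore
$$\ll T^\varepsilon d^{-2}\big(T^3N^{1/2}+T^{3/2}N^{3/4}\big)\ll N^{1+\varepsilon}d^{-2},\tag{5.6}$$
because $T^6\le N$. Together with (5.3) and (1.1), this gives
$$(2.5)\ll N^{1+\varepsilon}d^{-2}\sum_a\|\Phi_a\|^2\ll N^{1+\varepsilon}\kappa d^{-2}.$$
In view of (4.2), the bound (2.1) is proved.

## (6). Mean square estimates

The function $\sum_{d>T^2}\mu(d)\nu_d$ has $O(T^2)$ frequencies, each with coefficient $O(T^{-2})$. By the large sieve, its sum of squares over $n\le N$ is $O(NT^{-2})$. Summing (2.1) over $d\le T^2$ by Minkowski's inequality, we obtain
$$\sum_{n\le N}|\omega(n)-\nu(n)|^2\ll N^{1+\varepsilon}\kappa\qquad(T^6\le N).\tag{6.1}$$

To localize (6.1) we use Selberg's bound in the hyperbolic circle problem. Let $\Gamma$ be a principal congruence subgroup of $SL_2(\mathbb Z)$, and let $\rho$ be the hyperbolic distance. Suppose that $\operatorname{Im}\gamma w\le h$ for all $\gamma\in SL_2(\mathbb Z)$, where $h\ge1$. Then for $Y\ge2$, with an absolute implied constant,
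$$\#\{\gamma\in\Gamma:2\cosh\rho(i,\gamma w)\le Y\}=c_\Gamma Y+O(hY^{2/3}).\tag{6.2}$$

This is [I, Theorem 12.1], with the dependence on $\Gamma$ and $w$ made explicit. In that proof, the group and the points enter the error only through the spectral mass at $z\in\{i,w\}$ up to frequency $R\ge1$. By Bessel's inequality, as in [I, Proposition 7.2], this mass is
$$\ll R^2\,\#\{\gamma\in SL_2(\mathbb Z):\rho(z,\gamma z)\le1\}\ll hR^2.$$
The exceptional eigenvalues $s(1-s)$ have $s\le\frac12+\frac7{64}<\frac23$ by [K-S], so their terms are absorbed in the error.

For $\alpha,\beta\in\mathbb Z[i]$ with $|\alpha|^2-|\beta|^2=h\ge1$, the integer matrix
$$\mathbf g=\begin{pmatrix}\operatorname{Re}(\alpha+\beta)&\operatorname{Im}(\alpha-\beta)\\-\operatorname{Im}(\alpha+\beta)&\operatorname{Re}(\alpha-\beta)\end{pmatrix}$$
has determinant $h$, and $h\cosh\rho(i,\mathbf gi)=2|\alpha|^2-h$. If $\alpha$ and $\beta$ are restricted to given classes modulo $k$, these matrices form at most $h^2(2k)^3$ orbits of $\Gamma(2k)$. By (6.2), the number of such pairs with $|\alpha|^2\le Y$ is
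$$cY+O\big((hk)^{O(1)}Y^{2/3}\big),\qquad c\text{ independent of }Y.\tag{6.3}$$

Write $\omega=\sum_a\omega^{(a)}$, where $\omega^{(a)}$ collects the terms with a given $a$. Put $D(n)=\sum_a\omega^{(a)}(n)^2$. For $X\le2N$ we have
$$\sum_{n\le X}\big((\omega(n)-\nu(n))^2-D(n)\big)=c_*X+O(T^{C_0}N^{2/3}),\tag{6.4}$$
with $c_*$ independent of $X$ and $C_0\ge1$ absolute. Indeed, expanding the square gives $T^{O(1)}$ terms, with coefficients and moduli of size $T^{O(1)}$. They are of three kinds.

- Terms from $\omega^{(a)}\omega^{(a')}$ with $a\ne a'$ are evaluated by (6.3).
- Terms from $\omega\nu$ are sums of periodic functions over the lattice points of a disc. The error is $O(T^{O(1)}N^{1/2})$.
- Terms from $\nu^2$ are geometric sums.

Take $X=N$ in (6.4). Since $D\ge0$, (6.1) gives $c_*\le O(N^\varepsilon\kappa+T^{C_0}N^{-1/3})$. By the divisor bound and (1.1), for $H\le N$,
$$\sum_{N<n\le N+H}D(n)\ll N^\varepsilon\sum_a\ \sum_{N<|\alpha|^2-a\le N+H}\Phi_a(\alpha)^2\ll N^\varepsilon\big(\kappa H+T^{C_0}N^{1/2}\big),$$
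after enlarging $C_0$ if necessary. Differencing (6.4) now yields
$$\sum_{N<n\le N+H}|\omega(n)-\nu(n)|^2\ll N^\varepsilon\big(\kappa H+T^{C_0}N^{2/3}\big)\qquad(T^6\le N,\ H\le N).\tag{6.5}$$

## (7). Lower bound on the major arcs

Let $T=N^\sigma$ with $\sigma>0$ fixed. Let $I\subset(0,2N]$ be an interval of length $H\ge T^6$. We show that
$$\nu(n)\gg(\log\log N)^{-2}\quad\text{for all but }O(N^\varepsilon\kappa H)\text{ integers }n\in I\text{ with }n\equiv n_0\ (\mathrm{mod}\ 24).\tag{7.1}$$

By Möbius inversion and the normalization of $\Phi_v$,
$$\sum_d\mu(d)c_d(\theta)=\mathbb E\int e\big(\theta(|\alpha|^2-a(v))\big)\,d\alpha.$$
The integral is taken against a product of probability measures on the rings $\mathbb Z_p[i]$. For $p\mid a(v)$ the measure is uniform on the closure of $L_v^\times$. For the other primes it is uniform on $\mathbb Z_p[i]\setminus p\mathbb Z_p[i]$.

Let $\sigma_{v,p}$ be the density of the norm under the measure at $p$. For $p\mid a(v)$ it is given by (3.1). For $p\nmid2a(v)$, counting modulo $p$ and applying Hensel's lemma gives
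$$\sigma_{v,p}(m)=1+\frac{\chi(p)r_p(m)}{p+\chi(p)},\qquad r_p(m)=p\,1_{p\mid m}-1.\tag{7.2}$$
At 2, the norm is uniform on $1+4\mathbb Z_2$ with probability $\frac23$ and uniform on $2+8\mathbb Z_2$ with probability $\frac13$. Hence $\sigma_{v,2}\sigma_{v,3}$ equals 4 on the six classes in (0.1) and vanishes elsewhere.

For $p\ge5$, the function $u_{v,p}=\sigma_{v,p}-1$ has period $p$ and mean zero. Keeping the frequencies that lie in $\mathfrak M$, we find for $n\equiv n_0\pmod{24}$
$$\nu(n)=4\sum_{q\in\mathcal Q,\ q\le T}g_q(n),\qquad g_q(n)=\mathbb E\prod_{p\mid q}u_{v,p}(n+a(v)).\tag{7.3}$$
We use the second formula to define $g_q$ on all integers. With $a=a(v)$, we have
$$|u_{v,p}(n+a)|\le3\,\frac{(p,a(n+a))}p.\tag{7.4}$$

**Case I.** $q\le T^\tau$.

The quantity $u_{v,p}(n+a(v))$ depends on $v$ only modulo $p$. Let $\bar u_p(n)$ be its average over $\mathcal C_p$. From the equation $AC-B^2=a^2$, the set $\mathcal C_p$ has $p^2+\chi(p)p$ points with each nonzero value of $a$. It has $p^2-1$ points with $a=0$, half of them with each sign $\epsilon_p$. By (3.1) and (7.2),
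$$\bar u_p(n)=-\frac{r_p(n)}{p-1}\cdot\frac{(1+\chi(p))p+1}{p^2+(1+\chi(p))p+1}.$$
Thus $|\bar u_p(n)|\le3(p,n)/p^2$. Moreover $\bar u_p(n)>0$ if $p\nmid n$, and $1+\bar u_p(n)\ge(1+1/p)^{-2}$ if $p\mid n$. By (0.6), for $1\le n\le2N$,
$$\sum_{q\in\mathcal Q,\ q\le T^\tau}g_q(n)=\prod_{p\ge5}\big(1+\bar u_p(n)\big)+O(N^\varepsilon T^{-\tau})\gg(\log\log N)^{-2}.\tag{7.5}$$

**Case II.** $T^\tau<q\le T$.

Let $1\le n\le T^4$, and let $k\in\mathcal Q$ with $k\le T$. For $k'\mid k$, the condition $k'\mid a(n+a)$ confines $a$ to $O(T^\varepsilon)$ classes modulo $k'$. By (7.4) and (0.5),
$$\sum_{q\le T,\ k\mid q}|g_q(n)|\ll T^\varepsilon\,\mathbb E\,\frac{(k,a(n+a))}k\ll T^\varepsilon k^{-\eta}.\tag{7.6}$$

For $T^\tau\le Q\le T$, let $g$ be the sum of the $g_q$ with $Q<q\le\min(2Q,T)$. Choose an integer $s\le3/\tau$ with $T^2\le Q^s\le T^3$. The frequencies of $g^s$ have denominators $O(T^3)$. Since $H\ge T^6$, the large sieve gives
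$$\sum_{n\in I}g(n)^{2s}\ll H\operatorname{mean}(g^{2s})=H\sum_{q_1,\dots,q_{2s}}\operatorname{mean}(g_{q_1}\cdots g_{q_{2s}}).$$

A term vanishes unless each prime dividing $q_1\cdots q_{2s}$ divides at least two of the $q_j$. In that case the least common multiple of the $q_j$ is at most $(q_1\cdots q_{2s})^{1/2}\ll T^3$. The mean is then bounded by a constant times the average of the absolute value over $n\le T^4$. Also, with $k_j=(q_j,q_1\cdots q_{j-1})$,
$$k_1\cdots k_{2s}=\frac{q_1\cdots q_{2s}}{[q_1,\dots,q_{2s}]}\ge Q^s\ge T^2.$$
It follows that
$$\operatorname{mean}(g^{2s})\ll T^{-2\eta}\max_{1\le n\le T^4}\sum_{q_1,\dots,q_{2s}}\prod_jk_j^\eta|g_{q_j}(n)|.$$

Sum over $q_{2s},\dots,q_1$ in that order. At each step $k_j$ has $O(T^\varepsilon)$ possible values, and (7.6) applies. Hence
$$\sum_{n\in I}g(n)^{2s}\ll T^\varepsilon\kappa H.$$
So $|g(n)|\le(\log N)^{-2}$ outside a set of $O(N^\varepsilon\kappa H)$ integers of $I$. Summing over dyadic $Q$ and using (7.3) and (7.5), we obtain (7.1).

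**Proof of Theorem 1.** It suffices to treat each class $n_0$. Let $n$ be missing, and suppose that it lies neither in $\mathcal Z$ nor in the exceptional set of (7.1). Then $\omega(n)=0$ by (1.2), so
$$|\omega(n)-\nu(n)|\gg(\log\log N)^{-2}.$$

For (i), take $T=N^{1/6}$ and $I=(0,N]$. We have
$$|\mathcal Z\cap I|\ll T\sum_{d>T^2}N/d^2\ll N/T.$$
By (6.1) and (7.1), there are $O(N^{1+\varepsilon}\kappa)=O(N^{1-\eta/3+\varepsilon})$ missing integers up to $N$. As $\eta$ may be taken arbitrarily close to $(\delta-1)/2$, this proves (i).

For (ii), take $I=(N,N+H]$ and $T=N^\sigma$ with
$$\sigma=\min\Big(\frac19,\ \frac{\vartheta-2/3}{C_0+1}\Big).$$
Then $H\ge T^6$ and $T^{C_0}N^{2/3}\le H/T$. Also $|\mathcal Z\cap I|\ll H/T+TN^{1/2}\ll H/T$. By (6.5) and (7.1), the interval $I$ contains $O(HN^{\varepsilon-2\eta\sigma})$ missing integers. ∎

**Remark.** The exponent in (i) comes from the saving $T^{1-\delta}$ and the restriction $T^6\le N$. The main obstacle to a larger $T$ is (5.6), where the correlations $I(a,a')$ are summed in absolute value.

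## (8). Application to primes

**Proof of Theorem 2.** A prime $p>3$ is a curvature exactly when its class modulo 24 lies in $\mathcal U$ and $p$ is not missing. The first formula therefore follows from Theorem 1(i).

For $X^{3/5+\varepsilon}\le H\le X$, each of the eight reduced classes modulo 24 contains $(1+o(1))H/(8\log X)$ primes in $(X,X+H]$; see [PPS]. If $H\ge X^\vartheta$ with $\vartheta>2/3$, then by Theorem 1(ii) only $O(HX^{-c(\vartheta)})$ of these primes are missing. This gives the second formula. ∎

In particular, consecutive prime curvatures $p<p'$ of $P$ satisfy $p'-p\ll p^{2/3+\varepsilon}$.
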